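\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{propA}{Proposition \ref{prop:mart}}
\newtheorem*{propB}{Proposition \ref{prop:obs}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{A lattice model for every SLE$_\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
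The Schramm-Loewner evolutions known to arise from a fixed planar lattice have a parameter $\kappa$ in $[2,8]$, that is, a central charge $c\geq-2$. For every $\kappa>0$, we construct a Markovian exploration of the triangular lattice, and we prove that it converges to chordal $\SLE_\kappa$ (as a Loewner chain, and also in the Hausdorff sense when $\kappa\leq4$). Its transition probabilities are computed from a random walk that drifts along the boundary of the unexplored region. They involve neither the mesh size nor any conformal map. In particular, the whole range $c\leq1$ of central charges considered by Kontsevich and Suhov occurs on the lattice.
\end{abstract}

\tableofcontents

\section{Introduction}

We show in this paper that chordal $\SLE_\kappa$ is the scaling limit of a lattice model, whatever the value of $\kappa$. Since any curve can be rounded to a lattice path, let us say what we require of a model. It should be a Markov chain on lattice domains with a marked boundary point, it should erode the domain from that point, and its transition probabilities should be given by one rule, which does not see the mesh size.

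\begin{thm}\label{thm:main}
For every $\kappa>0$, the exploration process of the triangular lattice given by Definition \ref{def:expl} converges to chordal $\SLE_\kappa$ as the mesh size goes to $0$. The convergence holds for the driving functions, and for the unexplored domains in the Carath\'eodory sense. If $\kappa\leq4$, the explored sets also converge to the SLE curve in the Hausdorff sense.
\end{thm}

The central charge of $\SLE_\kappa$ is $c=(3\kappa-8)(6-\kappa)/2\kappa$. With the interfaces of lattice models in mind, Kontsevich and Suhov \cite{KS} predicted a conformally covariant measure on simple loops for each $c\leq1$. Benoist and Dub\'edat \cite{BD} obtained the case $c=-2$ from the exploration process of the uniform spanning tree. The continuous side of the question has since been settled for all $c\leq 1$: existence by Zhan \cite{Zhan}, and uniqueness by Baverez and Jego \cite{BJ}.

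The discrete side has not gone past $c=-2$. Convergence theorems are available at $\kappa=2$ and $8$ \cite{LSW}, at $\kappa=6$ \cite{Smi}, at $\kappa=3$ and $16/3$ \cite{CDHKS}, and at $\kappa=4$ \cite{SS,OAI}. Random walk loop soups give $\kappa\in(8/3,4]$ \cite{BCL,Lupu}. Cai \cite{Cai} recently reached $\kappa\in[2,8/3)$ with loop-catchers, and proved that Brownian loop-catchers do not exist for $c<-2$. Outside the interval $[2,8]$, there are conjectures \cite{KL,Lawb,KMSW,GKMW} and theorems about random planar maps \cite{GMS}. To our knowledge, no model on a fixed lattice had been proved to converge to an $\SLE_\kappa$ with $\kappa<2$ or $\kappa>8$.

Let us describe the model. We write
\begin{equation}\label{eq:param}
\frac4\kappa=n+\alpha,\qquad n\in\{0,1,2,\dots\},\qquad \alpha\in[0,1),\qquad J=\sqrt3\,\tan\frac{\pi\alpha}{2}.
\end{equation}
The unexplored region is a lattice polygon. On its boundary there is a fixed target, and a moving \emph{window} made of $n$ consecutive vertices (an edge if $n=0$). Consider the random walk that crosses each edge at rate $1$, and that is in addition carried along the boundary, away from the window, at rate $J$. The \emph{potential} $u$ is the function which is harmonic for this walk off the window, with prescribed values at the target (Definition \ref{def:pot}). At each step, either the window slides by one edge, or one triangle next to it is removed. Regions that get cut off from the target are discarded.

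\begin{propA}[informal version]
There are probabilities for these moves that make the potential a martingale.
\end{propA}

The weights are found by solving linear equations, and the point is that they are non-negative. This is a consequence of planarity, through Fomin's identity \cite{Fom}.

Let $\psi$ map the polygon conformally to the upper half-plane, the window to $0$ and the target to $\infty$.

\begin{propB}[informal version]
In the scaling limit, the increments of $u$ are those of $\re\big(e^{i\pi\alpha/2}\psi^{1-4/\kappa}\big)$, or of $\log|\psi|$ if $\kappa=4$, up to a factor that does not depend on the polygon.
\end{propB}

The theorem follows, because $(g_t-W_t)^{1-4/\kappa}$ is a local martingale for $\SLE_\kappa$. Two difficulties arise in Proposition \ref{prop:obs}: the boundary is arbitrarily rough, and for $n\geq2$ the potential changes sign, so that no Harnack inequality is available. We deal with both by means of the tiling by rectangles associated with $u$, as in \cite{BSST}. The drift forces the boundary of this tiling to follow two straight lines, whatever the shape of the polygon. The tiling also has bounded multiplicity, which allows us to imitate Cartwright's growth estimate for multivalent functions \cite{Car}.

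The idea of designing a model around its martingale is due to Schramm and Sheffield \cite{SS}, whose harmonic explorer is the limiting case $n=0$, $J=\infty$ of our process. For $n=1$ and $J=\infty$, the potential is the Poisson kernel used in \cite{LSW}. The relations between SLE, conformal maps to wedges or triangles, and obliquely reflected Brownian motion go back to \cite{LSWr,Dub1,Dub2}.

Let us also say what we do not prove. Our processes are growth models rather than Gibbs measures, so the conjectures of \cite{KL,Lawb,KMSW,GKMW}, which concern other models, are not addressed. We treat chordal SLE and not the loop measure itself, and we do not claim convergence for the uniform distance between curves.

Section \ref{sec:back} fixes the notation and collects the consequences of Fomin's identity. We define the exploration process in Section \ref{sec:expl}. Section \ref{sec:comp} contains the a priori estimates, and Section \ref{sec:obs} identifies the limit of the potential. Theorem \ref{thm:main} is stated precisely and proved in Section \ref{sec:sle}.

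\section{Background}\label{sec:back}

We fix $\kappa>0$, define $n,\alpha,J$ by \eqref{eq:param}, and set
$$
\tau=\tan\frac{\pi\alpha}2,\qquad N=\max(n,2).
$$
Constants may depend on $\kappa$.

\subsection{Polygons and windows}

We work on the triangular lattice with edges of length $\delta$, placed so that $\delta\ZZ$ is a set of vertices. A \emph{polygon} is the closed region bounded by a simple cycle of the lattice. We also regard it as a graph. This graph has no cut vertex, and two vertices can disconnect it only if they are adjacent. Functions on vertices are extended linearly to triangles.

The \emph{target} consists of the vertices $b_j=-(j-1)\delta$, $1\leq j\leq N$. The \emph{half-hexagon} of radius $\rho\in\delta\ZZ$ is the upper half of the regular hexagon centered at $0$ with two vertices at $\pm\rho$. Its \emph{rim} is the union of its three upper sides. We fix an integer $M\geq10(n+2)$ with the following property.
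\begin{itemize}
\item[(H)] In a half-hexagon of radius at least $M\delta$, any $p\leq n$ vertices of the rim can be joined to any $p$ consecutive target vertices by disjoint paths, which meet the rim and the target only at their endpoints.
\end{itemize}
To build such paths, move inwards and use a different concentric layer to bring each path to one of $p$ parallel lattice lines issued from the target. We call $Q$ the half-hexagon of radius $M\delta$.

\begin{defn}
A \emph{state} is a pair $(P,e_0)$, where $P$ is a polygon that agrees with $\overline\HH$ in the disc $B(0,2M\delta)$, and $e_0$ is a boundary vertex outside this disc. We number the boundary vertices $\dots,e_{-1},e_0,e_1,\dots$ counterclockwise.
\begin{itemize}
\item The \emph{window} is $I=\{e_1,\dots,e_n\}$. It is empty if $n=0$.
\item The \emph{left arc} runs counterclockwise from the vertex $\delta$ to $e_0$, and the \emph{right arc} from $e_{n+1}$ to the vertex $-N\delta$.
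\item A set $R$ of vertices is \emph{linked} if there are $|R|$ disjoint paths in $P$ from $R$ to $Q$. The state is linked if $I$ is.
\end{itemize}
\end{defn}

\subsection{Discrete harmonic objects}

If $z$ is on one of the two arcs, let $z^+$ be the next boundary vertex in the direction leading away from the window (that is, clockwise on the left arc and counterclockwise on the right arc). Set
$$
Lf(z)=\sum_{z'\sim z}\big(f(z')-f(z)\big)+J\big(f(z^+)-f(z)\big),
$$
the last term being present only on the two arcs.

\begin{defn}\label{def:pot}
The \emph{roots} of a state are the vertices of the window, together with $b_1$ if $n=1$, and with $b_1,b_2$ if $n=0$. There are $N$ of them. The \emph{potential} is the function $u$ on the vertices of $P$ such that
\begin{equation}\label{eq:pot}
Lu=0\ \text{ off the roots},\qquad u(b_1)=\dots=u(b_{N-1})=0,\qquad u(b_N)=1.
\end{equation}
\end{defn}

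We will use the maximum principle in the following form: every connected component of $\{u>m\}$ or of $\{u<m\}$ contains a root.

Consider more generally a Markov chain that jumps along the edges of a polygon, may be killed, and is stopped on a set $R$. We assume that it is eventually killed or stopped. Let $H(z,r)$ be the probability that the chain started at $z$ is stopped at $r\in R$. Let every vertex outside $R$ independently make one transition, and condition on the absence of cycles. We write $z\to r$ if the branch of $z$ in the resulting forest ends at $r$.

\begin{lem}[Fomin's identity \cite{Fom}, combined with Wilson's algorithm \cite{Wil}]\label{lem:fomin}
For distinct $r_1,\dots,r_p\in R$,
$$
\det\big[H(z_i,r_j)\big]_{i,j\leq p}=\sum_{\sigma\in S_p}\sgn(\sigma)\,\PP\big[z_i\to r_{\sigma(i)}\text{ for all }i\big].
$$
\end{lem}

Suppose that the $z_i$ and the $r_j$ are listed in order along two disjoint boundary arcs. By planarity, only one permutation can contribute, and it depends only on the directions of listing. The determinant thus has a fixed sign. It is non-zero as soon as the two families can be joined by disjoint paths that the chain may follow. Together with (H), this shows that \emph{a linked state has a unique potential}: the conditions at the target determine the values at the roots.

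\begin{lem}\label{lem:sign}
Let $L'$ be the generator of a walk on the polygon of a state, with positive rates along all oriented edges.
\begin{enumerate}
\item[(i)] Let $n\geq1$, and let $R$ be a linked set of $n$ or $n+1$ consecutive boundary vertices outside $Q$. Let $f\not\equiv0$ be $L'$-harmonic off $R$ (and off $b_1$ if $n=1$). Assume that $f$ vanishes at $b_1,\dots,b_{N-1}$, and also at $b_N$ if $|R|=n+1$. Then each vertex of $R$ is a positive strict local maximum or a negative strict local minimum of $f$. In particular, maxima and minima alternate along $R$.
\item[(ii)] If in addition $R=I$ and $f(e_1)>0$, then $f$ is non-decreasing along the left arc, oriented counterclockwise.
\item[(iii)] If $n\leq1$, the solution of \eqref{eq:pot} for $L'$ is strictly increasing along the boundary, from $b_1$ counterclockwise to the other root.
\end{enumerate}
\end{lem}

\begin{proof}
If $n=1$, we kill the walk at $b_1$.

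(i) Suppose that the conclusion fails at $r\in R$. Then $f(r)=\theta f(z)$ for some neighbor $z$ and some $\theta\in[0,1]$. Stop the walk on $R\setminus\{r\}$ only. When it is at $r$, let it jump to $z$ with probability $\theta$, and kill it otherwise. Since $r$ is not a cut vertex, this chain is eventually stopped or killed, and $f$ is harmonic for it. By (H), the set $R\setminus\{r\}$ is joined by disjoint paths avoiding $r$ to $|R|-1$ target vertices where $f$ vanishes (other than $b_1$ if $n=1$). The corresponding determinant is non-zero. Hence $f$ vanishes on $R\setminus\{r\}$, and so everywhere, a contradiction.

(ii) The function $f$ is a multiple of the determinant with rows $z,b_1,\dots,b_{n-1}$ and columns $e_1,\dots,e_n$. For $z$ on the left arc, and for $z=e_1$, this gives
$$
f(z)=C\,\PP\big[z\to e_1,\ b_i\to e_{i+1}\text{ for }i<n\big],
$$
and $C>0$ since $f(e_1)>0$. If $z\to e_1$, the branch of $z$ separates the boundary vertices between $z$ and $e_1$ from the other roots. These vertices are therefore attached to $e_1$ as well.

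(iii) The solution is a positive multiple of $\PP[z\to r]$, where $r$ is the root other than $b_1$. If $z$ comes before $z'$, then $z\to r$ implies $z'\to r$, as above. The event $\{z\to b_1,\ z'\to r\}$ has positive probability, since the two branches may follow the boundary.
\end{proof}

\subsection{Conformal maps and Loewner chains}

Given a state, let $\psi:P\to\overline\HH\cup\{\infty\}$ be the conformal map with
$$
\psi(e_0)=0,\qquad \psi(z)=-1/z+O(1)\quad\text{as }z\to0.
$$
It sends the left arc to $\RR_-$ and the right arc to $\RR_+$.

We call a state \emph{$r$-regular} if it is linked, if $P\subset B(0,1/r)$, if $P$ agrees with $\overline\HH$ in $B(0,r)$, and if $|e_0|\geq r$. The notation $o(1)$ refers to $\delta\to0$ with $r$ fixed, and is uniform over $r$-regular states. By Schwarz reflection and Koebe's theorems, the maps $\psi^{-1}$ form a precompact family of conformal maps, and $\psi(z)+1/z$ is uniformly bounded on $P$.

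\begin{lem}\label{lem:small}
Let $X\subset P$ be a connected set of diameter $O(\delta)$, at a distance from $0$ bounded below. The union of $X$ and of the points that it separates from $0$ has an image under $\psi$ of diameter $o(1)$.
\end{lem}

\begin{proof}
Away from $0$, the image of $\psi$ has bounded area. By the length-area inequality, some circle around $X$ of radius at most $\sqrt\delta$ meets $P$ in a set whose image has length $O(|\log\delta|^{-1/2})$. One component of this image separates $\psi(X)$ from $\infty$ in $\overline\HH$.
\end{proof}

Recall that chordal $\SLE_\kappa$ is the Loewner chain $\partial_tg_t=2/(g_t-\sqrt\kappa B_t)$, where $B$ is a standard Brownian motion. For $\kappa\leq4$, its hulls are the initial segments of a simple curve $\gamma$, which meets $\RR$ only at $0$ \cite{RS}. We will identify the driving function through the following criterion.

\begin{lem}[\cite{LSW}, Section 3.3]\label{lem:lsw}
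For each $\delta$, let $(t_k,W_k)_{k\geq0}$ be a process started at $(0,0)$, adapted to $(\F_k)$, with $t_k$ non-decreasing. Let $\sigma$ be the first time when $t_k$ or $|W_k|$ reaches a fixed level. For a stopping time $k\leq\sigma$ and $\eps\in(0,1)$, let $m$ be the first time after $k$ when $t_m-t_k\geq\eps^2$ or $|W_m-W_k|\geq\eps$. Assume that these times are finite, that the steps made before them are uniformly $o(1)$, and that for each $\eps$ and all small enough $\delta$,
\begin{equation}\label{eq:key}
\begin{split}
\big|\EE[W_m-W_k\mid\F_k]\big|&\leq C\eps^3,\\
\big|\EE[(W_m-W_k)^2-\kappa(t_m-t_k)\mid\F_k]\big|&\leq C\eps^3,
\end{split}
\end{equation}
with $C$ independent of $\eps$. Then there are couplings with $B$ in which $\max_{k\leq\sigma}|W_k-\sqrt\kappa B_{t_k}|$ tends to $0$ in probability.
\end{lem}

\section{The exploration process}\label{sec:expl}

\subsection{Bottlenecks}

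A \emph{bottleneck} of a linked state is a set $S\neq I$ of $n$ vertices that meets every path from $I$ to $Q$. A linked state with no bottleneck is called \emph{reduced}. If $n\leq1$, every state is reduced.

\begin{lem}\label{lem:neck}
A bottleneck $S$ is the window of a linked state with a strictly smaller polygon $P'$. The potential of this state is the restriction of $u$.
\end{lem}

\begin{proof}
Take disjoint paths $\pi_j$ from $e_j$ to $Q$, stopped on the rim. Then $S=\{s_1,\dots,s_n\}$ with $s_j\in\pi_j$. The paths $\pi_j$ and $\pi_{j+1}$, the edge $e_je_{j+1}$ and an arc of the rim bound a polygon, which contains no vertex of $S$ other than $s_j$ and $s_{j+1}$. If these two were not adjacent, removing them would leave a connected graph meeting both $I$ and $Q$. So $s_1,\dots,s_n$ is a lattice path.

One can go from $e_1$ to $Q$ along the left arc, and by planarity this route avoids $\pi_j$ for $j\geq2$. Hence $s_1$ is $e_1$ or lies on the left arc. Likewise, $s_n$ is $e_n$ or lies on the right arc. The path $S$ and the boundary arc from $s_n$ to $s_1$ through the target thus bound a polygon $P'$, and $P'\neq P$ because $S\neq I$. The final portions of the $\pi_j$ show that $S$ is linked in $P'$. The equations \eqref{eq:pot} at the vertices of $P'\setminus S$ are unchanged.
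\end{proof}

We \emph{reduce} a linked state by cutting along bottlenecks, in some fixed order, until none is left. Note that the final window is either $I$ or a bottleneck of the original state. Note also that a bottleneck, which joins the two sides of the window in fewer than $n$ steps, cannot penetrate by more than $n\delta$ into a disc $B(0,\rho)$ which misses the window and in which $P$ agrees with $\overline\HH$.

From now on in this section, $(P,e_0)$ is a reduced state. We write $x=e_0$ and $y=e_1$, and we call $v$ the third vertex of the triangle of $P$ that contains the edge $xy$.

\begin{lem}\label{lem:menger}
The set $\{x\}\cup I$ is linked, and $I$ remains linked when the edge $xy$ is deleted. If $n\geq2$, then $v$ is an interior vertex or lies on the left arc.
\end{lem}

\begin{proof}
The only set of at most $n$ vertices that meets every path from $I$ to $Q$ is $I$, and it does not separate $x$ from $Q$. By Menger's theorem, $\{x\}\cup I$ is linked. If fewer than $n$ vertices separated $I$ from $Q$ after the deletion of $xy$, we could add $x$ to them and contradict the first sentence. We would also contradict it if $n\geq2$ and $v$ were in the window or on the right arc, by using $x$, $v$ and the window vertices that come after $v$.
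\end{proof}

\subsection{Sliding or peeling}

Let $u^-$ be the potential of the state $(P,e_{-1})$, which is linked by Lemma \ref{lem:menger}. When $n=0$, let also $u^+$ be the potential of $(P,e_1)$. Let $L^\circ$ be the operator $L$ with the edge $xy$ deleted (this edge carries no drift), and let $u^\circ$ solve \eqref{eq:pot} for $L^\circ$. It exists and is unique by Lemmas \ref{lem:fomin} and \ref{lem:menger}.

\begin{lem}\label{lem:first}
If $n\geq1$, then $u$ is a convex combination of $u^\circ$ and $u^-$. If $n=0$, it is a convex combination of $u^\circ$, $u^-$ and $u^+$. In both cases the weights are unique and positive.
\end{lem}

\begin{proof}
Let $n\geq1$. Consider the functions that vanish on the target and are $L$-harmonic off $x$ and the roots. There are $n+1$ free values and $n$ conditions, so a non-zero one exists. By Lemma \ref{lem:sign}(i), no non-zero one vanishes at $x$. They are thus the multiples of a single function $w$, and
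$$
u^-=u+\mu w,\qquad u^\circ=u+\lambda w .
$$
Changing all signs if necessary, we assume $u(e_1)>0$, and we choose $w(x)>0$. By Lemma \ref{lem:sign}(i), the vertex $e_n$ is a strict local maximum of one of the functions $u,w$, and a strict local minimum of the other. If $L^-$ is the operator of the state $(P,e_{-1})$, the numbers $L^-u(e_n)$ and $L^-w(e_n)$ therefore have opposite signs. As $L^-u^-(e_n)=0$, we get $\mu>0$.

On the other hand, $L^\circ u(x)=u(x)-u(e_1)<0$, and $L^\circ w(x)<0$ because $x$ is a strict local maximum of $w$. As $L^\circ u^\circ(x)=0$, we get $\lambda<0$.

Let now $n=0$. Let $G_z$ be the Green function of $L$ killed on the target, so that $LG_z=-\mathbf 1_{\{z\}}$ off the target. Applying $L$ to each of the three functions gives
$$
u^--u=\beta_-G_x,\qquad u^+-u=-\beta_+G_y,\qquad u^\circ-u=-\beta\,(G_x-G_y),
$$
where
$$
\beta_-=J\big(u^-(y)-u^-(e_{-1})\big),\quad \beta_+=J\big(u^+(e_2)-u^+(x)\big),\quad \beta=u^\circ(y)-u^\circ(x).
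$$
Here $J>0$. The three numbers are positive by Lemma \ref{lem:sign}(iii), whose proof does not use the edge $xy$ to compare $x$ and $y$. The weights of $u^\circ,u^-,u^+$ are proportional to $1/\beta$, $1/\beta_-$, $1/\beta_+$.
\end{proof}

Let $P^\circ$ be the polygon obtained by removing from $P$ the triangle $xyv$, along with any part that this disconnects from $0$. If $v$ is an interior vertex of $P$, the boundary of $P^\circ$ visits $x,v,y$ in this order, and we have to decide whether $v$ joins the left arc. Let $u^v$ and $u^x$ be the potentials of $(P^\circ,v)$ and $(P^\circ,x)$, whenever these are linked states. We say that the peeling is \emph{free} if $v$ is an interior vertex and $\{v\}\cup I$ is linked in $P^\circ$.

\begin{lem}\label{lem:second}
If the peeling is free, then $u^\circ$ is a unique convex combination of $u^v$ and $u^x$. If $v$ is on the right arc, then $u^\circ=u^x$ on $P^\circ$. In the remaining cases, $u^\circ=u^v$ on $P^\circ$, or on the polygon cut from $(P^\circ,v)$ by a bottleneck.
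\end{lem}

\begin{proof}
Assume that the peeling is free. The operator $L^\circ$ then lives on $P^\circ$, and differs from the operator $L^v$ of the state $(P^\circ,v)$ only in that $v$ has no drift.

If $n\geq1$, we repeat the previous proof in $P^\circ$, with $u^\circ$ and $v$ in the roles of $u$ and $x$. Taking $u^\circ(e_1)>0$, we find a function $w$ with a positive strict local maximum at $v$ such that
$$
u^x=u^\circ+\mu w,\qquad u^v=u^\circ+\lambda w,\qquad\mu>0.
$$
By Lemma \ref{lem:sign}(ii), $L^vu^\circ(v)=J(u^\circ(x)-u^\circ(v))\leq0$. Since $L^vw(v)<0$ and $L^vu^v(v)=0$, we get $\lambda\leq0$.

If $n=0$, let $G^\circ$ be the Green function of $L^\circ$. Then
$$
u^v-u^\circ=J\big(u^v(x)-u^v(v)\big)G^\circ_v,\qquad u^x-u^\circ=J\big(u^x(y)-u^x(v)\big)G^\circ_v,
$$
and the two coefficients have opposite signs by Lemma \ref{lem:sign}(iii).

Assume next that $v$ is a boundary vertex. Once $xy$ is deleted, the discarded part is attached to $P^\circ$ at $v$ only. If it contains no root, $u^\circ$ is constant on it, equal to $u^\circ(v)$, and discarding it does not affect the equation at $v$. By Lemma \ref{lem:menger}, it can contain a root only if $n=1$ and $v$ is on the right arc. In that case $v$ is the window of $(P^\circ,x)$, and no equation is imposed at $v$.

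Assume finally that $v$ is interior and that $\{v\}\cup I$ is not linked in $P^\circ$. The state $(P^\circ,v)$ is linked by Lemma \ref{lem:menger}. By Menger's theorem, a set $S$ of $n$ vertices separates $\{v\}\cup I$ from $Q$. It differs from $I$, which does not separate $v$ from $Q$, so it is a bottleneck. The vertex $v$ belongs to $S$ or is cut off by it. Hence $u^\circ$ and $u^v$ both restrict to the potential of the state with window $S$.
\end{proof}

\begin{defn}\label{def:expl}
The \emph{exploration process} is the Markov chain on reduced states with the following transitions.
\begin{enumerate}
\item Choose one of $u^\circ$, $u^-$ (and $u^+$ if $n=0$), with the weights of Lemma \ref{lem:first}. If $u^\pm$ is chosen, move to $(P,e_{\pm1})$.
\item If $u^\circ$ is chosen and the peeling is free, move to $(P^\circ,v)$ or $(P^\circ,x)$, with the weights of Lemma \ref{lem:second}. If it is not free, move to $(P^\circ,x)$ when $v$ is on the right arc, and to $(P^\circ,v)$ otherwise.
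\item Reduce the new state.
\end{enumerate}
We start from a polygon that agrees with $\overline\HH$ in $B(0,3M\delta)$, and we stop when the marked vertex enters this disc.
\end{defn}

For instance, if $n\geq1$, the window slides with probability
$$
\frac{u(x)-u^\circ(x)}{u^-(x)-u^\circ(x)}.
$$
There are finitely many states inside a given polygon, and from each of them a triangle is removed with positive probability. The process therefore stops almost surely. Let $u_k$ be the potential after $k$ steps, and let $(\F_k)$ be the natural filtration. Lemmas \ref{lem:neck}, \ref{lem:first} and \ref{lem:second} give the following.

\begin{prop}\label{prop:mart}
Fix $r>0$ and let $\delta$ be small. If the $k$-th state is $r$-regular, then $\EE[u_{k+1}(z)\mid\F_k]=u_k(z)$ for every vertex $z$ with $|z|\leq2r/3$.
\end{prop}

\section{Compactness}\label{sec:comp}

\subsection{The tiling of a state}

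Consider a linked state. We call \emph{faces} the triangles of $P$, together with one outer face for each boundary edge. Since $u$ is harmonic in the ordinary sense at interior vertices, there is a function $u^*$ on faces such that, across each oriented edge $zz'$,
$$
u^*(\text{left face})-u^*(\text{right face})=\frac{u(z')-u(z)}{\sqrt3}.
$$
These are the Cauchy-Riemann equations for $u+iu^*$, because the centers of adjacent triangles are at distance $\delta/\sqrt3$. The value of $u^*$ on a triangle is the mean of its values on the three adjacent faces.

The \emph{tile} of the edge $zz'$ is the rectangle of complex numbers whose real part lies between $u(z)$ and $u(z')$, and whose imaginary part lies between the values of $u^*$ on the two sides of $zz'$. Every tile is a point or has aspect ratio $\sqrt3$. Its \emph{size} is $|u(z')-u(z)|$.

We also assign to each vertex $z$ the value of $u^*$ on an adjacent face. If $z$ is on one of the arcs, we use the outer face of the boundary edge at $z$ other than $zz^+$. Let $f=u+iu^*$ be the resulting piecewise linear function on $P$.

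\begin{lem}\label{lem:tile}
The function $u^*-\tau u$ is constant on the right arc, and $u^*+\tau u$ is constant on the left arc. Almost every point of $\CC$ belongs to at most $N-1$ tiles.
\end{lem}

\begin{proof}
Let $z$ and $z^+$ be on the right arc. Turning counterclockwise around $z$, from one outer face to the other, we find
$$
u^*(z)-u^*(z^+)=\frac1{\sqrt3}\sum_{z'\sim z}\big(u(z')-u(z)\big)=-\tau\big(u(z^+)-u(z)\big).
$$
The left arc is symmetric.

Let $m$ be a value that $u$ does not take at any vertex. By the maximum principle, $\{u=m\}$ contains no loop, so it is a union of $p$ disjoint crosscuts. Each of the $p+1$ complementary regions contains a root, whence $p\leq N-1$. The function $u^*$ is strictly monotone along the sequence of faces visited by a crosscut. The tiles of the edges that it crosses thus cover the line $\{\re=m\}$ at most once, endpoints excepted.
\end{proof}

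We say that a tile is \emph{near} a triangle if its edge has an endpoint in that triangle. There are boundedly many tiles near a triangle. Their union is connected, and contains the values of $f$ at its three vertices.

\subsection{A doubling estimate}

Set $F=f\circ\psi^{-1}$ and $A(s,t)=\{\zeta\in\overline\HH: s\leq|\zeta|\leq t\}$. We freely view vertices and triangles in $\overline\HH$ through $\psi$. By Lemma \ref{lem:small}, the triangles that meet a fixed $A(s,t)$ have diameter $o(1)$, and $A(s,t)$ contains no root when $\delta$ is small.

\begin{prop}\label{prop:doubling}
There is a constant $C$, depending only on $\kappa$, with the following property. For all $r,\rho>0$, if $\delta$ is small enough, every $r$-regular state satisfies
$$
\osc_{A(\rho/2,4\rho)}F\leq C\,\osc_{A(\rho,2\rho)}F.
$$
\end{prop}

\begin{proof}
The properties that we use are preserved if $f$ is multiplied by a positive number and translated. It is thus enough to assume that $|F|\leq1$ on $A(\rho,2\rho)$, and to bound $|F|$ on $A(\rho/2,4\rho)$.

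Let $\Lambda$ be a large constant, and let $\chi$ be the piecewise linear function equal to $\min(1,\log^+|f|/\log\Lambda)$ at the vertices. Call a triangle \emph{exceptional} if it has a vertex where $|f|\leq\Lambda$, and a tile of size larger than $1$ near it. By connectedness, some tile of size larger than $1$ near this triangle comes within distance $\Lambda+C$ of the origin. By Lemma \ref{lem:tile}, there are $O(\Lambda^2)$ such tiles, hence $O(\Lambda^2)$ exceptional triangles.

Take a non-exceptional triangle on which $\chi$ is not constant, and let $s\leq1$ be the largest size of a tile near it. The Dirichlet energy of $\chi$ on this triangle is at most $Cs^2(1+|f|)^{-2}(\log\Lambda)^{-2}$, with $f$ evaluated at any of its vertices. By Lemma \ref{lem:tile} again, the total energy of $\chi$ outside the exceptional triangles is at most
$$
\frac{C}{(\log\Lambda)^2}\int_{|\omega|\leq\Lambda+C}\frac{d^2\omega}{(1+|\omega|)^2}\leq\frac{C}{\log\Lambda}.
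$$

The energy is conformally invariant, so we can read this bound in $\HH$. The exceptional triangles are bounded in number and have vanishing diameters, so most half-circles and most rays avoid them in $A(\rho/4,6\rho)$. Fix $\Lambda$ large enough. By the Cauchy-Schwarz inequality, we can find two half-circles, with radii in $(\rho/4,\rho/3)$ and $(5\rho,6\rho)$, and a radial segment joining them, which avoid the exceptional triangles and along which the total variation of $\chi$ is less than $1/2$. As $\chi$ vanishes somewhere on the segment, each triangle that meets the half-circles has a vertex where $|f|\leq\Lambda$. Since it is not exceptional, all the tiles near it are within distance $\Lambda+C$ of the origin.

The maximum principle now bounds $u$ between the half-circles. The two constants of Lemma \ref{lem:tile} are bounded, as we see at the endpoints of the half-circles. This bounds $u^*$ on the outer faces between the half-circles, and then on the triangles by the mean value property.
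\end{proof}

\subsection{Subsequential limits}

For $k\in\ZZ$ and $\zeta=|\zeta|e^{i\theta}\in\overline\HH\setminus\{0\}$, set
$$
\Phi_k(\zeta)=\re\big(e^{i\pi\alpha/2}\zeta^{-\alpha-k}\big)=|\zeta|^{-\alpha-k}\cos\Big((\alpha+k)\theta-\frac{\pi\alpha}2\Big),
$$
except that $\Phi_0(\zeta)=-\log|\zeta|$ if $\alpha=0$. On a half-circle centered at $0$, the function $\Phi_k$ has exactly $|k|$ zeros. They are simple, and none is an endpoint.

\begin{prop}\label{prop:limit}
From any sequence of $r$-regular states with $\delta\to0$, we can extract a subsequence, and find real numbers $K_\delta$ and $s_\delta\neq0$, such that $U_\delta=(u\circ\psi^{-1}-K_\delta)/s_\delta$ converges locally uniformly on $\overline\HH\setminus\{0\}$. The limit $U$ is not constant, and is a finite linear combination of $1$ and the $\Phi_k$.
\end{prop}

\begin{proof}
The function $u\circ\psi^{-1}$ is not constant on $A(1,2)$. For $n\leq1$ this follows from Lemma \ref{lem:sign}(iii). For $n\geq2$, it would otherwise be constant on the side of the target, where there is no root. We normalize $F$ so that $F(i)=0$ and $\osc_{A(1,2)}F=1$.

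Iterating Proposition \ref{prop:doubling} shows that $F$ is bounded on each $A(s,t)$ as $\delta\to0$, with a bound which is polynomial in $1/s$ and $t$. The corresponding tiles lie in a bounded set, so by Lemma \ref{lem:tile} the Dirichlet energy of $F$ on $A(s,t)$ is bounded too.

This gives asymptotic equicontinuity. Indeed, fix $\eps,\eta>0$. Only boundedly many triangles in $A(s,t)$ have a tile of size larger than $\eps$ near them. Around any point, the length-area inequality provides a circle (or a circular arc ending on $\RR$) of radius in $(\eta,\sqrt\eta)$, which avoids these triangles and along which $F$ varies by $O(|\log\eta|^{-1/2})$. As at the end of the previous proof, the oscillation of $F$ inside it is $O(\eps+|\log\eta|^{-1/2})$.

Along a subsequence, $\psi^{-1}$ converges to a conformal map, and $F$ converges locally uniformly on $\overline\HH\setminus\{0\}$ to a non-constant function $F_0$. Bounded discrete harmonic functions converge together with their discrete derivatives in the bulk, so $F_0$ is holomorphic in $\HH$. By Lemma \ref{lem:tile}, it maps $\RR_\pm\setminus\{0\}$ into a line of direction $e^{\pm i\pi\alpha/2}$, and it extends by reflection across both half-lines. The function $e^{-i\pi\alpha/2}\zeta^\alpha F_0'(\zeta)$ is then real on $\RR\setminus\{0\}$, and extends to $\CC\setminus\{0\}$. It grows at most polynomially at $0$ and $\infty$, so it is a Laurent polynomial with real coefficients. It remains to integrate and take real parts.
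\end{proof}

\section{Convergence of the potential}\label{sec:obs}

\subsection{Counting sign changes}

The roots bound the order of the singularities of $U$ from above, and the conditions at the target bound its order of vanishing from below.

\begin{lem}\label{lem:pole}
In Proposition \ref{prop:limit}, if $U$ is unbounded at $0$, with leading term a multiple of $\Phi_k$, then $|k|+1\leq n$. If the same holds at $\infty$, then $|k|+1\leq N-n$.
\end{lem}

\begin{proof}
There are $n$ roots tending to $0$ and $N-n$ tending to $\infty$, and the two proofs are the same. Choose $\rho$ so small that, in $\{|\zeta|\leq\rho\}$, there are $|k|+1$ rays along which $U$ has constant and alternating signs and $|U|$ tends to infinity. Take $m>\max_{|\zeta|=\rho}|U|$, and pick on each ray a point where $|U|>m$. For small $\delta$, the components of $\{|U_\delta|>m\}$ containing these points lie in $\{|\zeta|<\rho\}$, and each contains a root.

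We claim that they are distinct. Suppose, say, that two of the points are joined by a path in $\{U_\delta>m\}$. Close this path by following their rays outwards, and then the half-circle of radius $\rho$. We get a loop on which $U_\delta>-m$. Between the two rays there is a negative one. Followed from its chosen point to infinity, it crosses the loop exactly once, on the half-circle. The loop thus surrounds a component of $\{U_\delta<-m\}$, which cannot contain a root. This contradicts the maximum principle.
\end{proof}

\begin{lem}\label{lem:zero}
Let $n\geq2$ and $1\leq p\leq n$. Let $w_\delta$ be $L$-harmonic in $\overline\HH\cap B(0,r/2)$ and vanish at $b_1,\dots,b_p$. Assume that $w_\delta$ converges locally uniformly away from $0$. Assume also that, on the rim of some small half-hexagon, the limit has exactly $q$ zeros, none at an endpoint, and changes sign at each of them with non-zero one-sided derivatives. Then $q\geq p$.
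\end{lem}

\begin{proof}
Approximate the half-hexagon by a lattice one. Since discrete derivatives converge in the bulk, its rim splits, for small $\delta$, into $q+1$ consecutive blocks on which $w_\delta$ is alternately non-negative and non-positive, and not identically zero. Stop the walk on the rim, and set
$$
h_j(z)=\sum_{e\in\text{block }j}H(z,e)\,|w_\delta(e)|,\qquad\text{so that}\qquad w_\delta=\pm\sum_j(-1)^jh_j.
$$
Suppose that $q+1\leq p$. By multilinearity, $\det[h_j(b_i)]_{i,j\leq q+1}$ is a non-negative combination of determinants as in Lemma \ref{lem:fomin}, with some positive coefficient. These determinants have the same sign, and are non-zero by (H). The matrix is therefore invertible, which contradicts $w_\delta(b_1)=\dots=w_\delta(b_{q+1})=0$.
\end{proof}

We will apply this lemma to limits whose leading term at $0$ is a non-zero constant, or a non-zero multiple of $\Phi_k(-1/z)$. The zero set of the latter consists of $|k|$ rays, which are transverse to the rim. The hypothesis then holds with $q=0$ and $q=|k|$ respectively.

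\begin{prop}\label{prop:shape}
In Proposition \ref{prop:limit}, the constants can be chosen so that $U=\Phi_{n-1}$, and so that $K_\delta=0$ if $n\geq2$.
\end{prop}

\begin{proof}
The function $\Phi_k$ is unbounded at $0$ for $k\geq0$, and at $\infty$ for $k\leq-1$. By Lemma \ref{lem:pole}, the indices that occur in $U$ satisfy $k\leq n-1$. They also satisfy $k\geq-1$ if $n=0$, and $k\geq0$ if $n\geq1$. This settles the cases $n=0$ and $n=1$.

Let $n\geq2$. As there is no root near the target, the value $-K_\delta/s_\delta$ of $U_\delta$ at $b_1$ is bounded by the maximum of $|U_\delta|$ on the unit half-circle. After a further extraction, we may thus take $K_\delta=0$. Lemma \ref{lem:zero} with $p=n-1$ shows that the leading term of $U$ at $\infty$ is a multiple of some $\Phi_k$ with $k\geq n-1$. So $\Phi_{n-1}$ is the only term.
\end{proof}

\subsection{The normalization}

We write $\Phi=\Phi_{n-1}$ from now on. Since $n+\alpha=4/\kappa$, there is a constant $C_\kappa\neq0$ such that
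\begin{equation}\label{eq:der}
\Phi'(\zeta)=C_\kappa\,\zeta^{-4/\kappa}\qquad\text{for }\zeta>0.
\end{equation}
Let $z_1,z_2,z_3$ be the vertices nearest to $-r/2$, $-r/3$, $-r/4$. In an $r$-regular state they lie on the right arc. By compactness, the numbers $\psi(z_i)$ are bounded, and bounded away from $0$ and from each other.

\begin{prop}\label{prop:obs}
For each $r>0$ there are numbers $S_\delta\neq0$ such that, uniformly over $r$-regular states,
$$
\frac{u(z_i)-u(z_j)}{S_\delta}=\Phi(\psi(z_i))-\Phi(\psi(z_j))+o(1).
$$
\end{prop}

\begin{proof}
For each $\delta$, choose one reference state, and define $S_\delta$ so that the identity is exact for it when $(i,j)=(1,2)$. By Proposition \ref{prop:shape}, it suffices to show the following. Given two sequences of $r$-regular states with the same mesh sizes, along which Proposition \ref{prop:shape} holds with constants $(K,s)$ and $(K',s')$, we have $s'/s\to1$.

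Exchanging the sequences and extracting, we may assume that $s'/s\to\theta\in[-1,1]$, and that the two conformal maps converge in $\overline\HH\cap B(0,r)$. We still call their limits $\psi$ and $\psi'$. The function $w_\delta=(u-u')/s$ vanishes on the whole target. It is $L$-harmonic off the roots in $\overline\HH\cap B(0,3r/4)$, where the two states have the same operator. With $C_\delta=(K-K')/s$,
$$
w_\delta-C_\delta\longrightarrow\Phi\circ\psi-\theta\,\Phi\circ\psi'
$$
locally uniformly away from $0$. Suppose that $\theta\neq1$. The leading term of the right-hand side at $0$ is then $(1-\theta)\Phi(-1/z)$.

If $n\geq2$, we have $C_\delta=0$. Lemma \ref{lem:zero}, with $p=n$ and $q=n-1$, gives a contradiction.

If $n=1$, the function $w_\delta$ cannot have a constant strict sign on the rim of a small half-hexagon, since it vanishes at $b_1$ and at the non-root $b_2$. So $C_\delta$ is bounded, and a subsequential limit of $w_\delta$ has zeros arbitrarily close to $0$. But as $z\to0$, the function $\Phi(-1/z)$ is positive and comparable to $|z|^\alpha$ if $\alpha>0$, and it tends to $-\infty$ if $\alpha=0$. In both cases the limit has no zero near $0$, whatever the additive constant.

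If $n=0$, we may assume that $C_\delta\geq0$, up to an extraction and a change of sign. As $w_\delta$ vanishes at both roots, the maximum principle gives $w_\delta\leq C_\delta+O(1)$ in $B(0,r/2)$. The limit of $w_\delta-C_\delta$ is thus bounded above near $0$. However, $\Phi(-1/z)=\Phi_{-1}(-1/z)$ is unbounded in both directions.
\end{proof}

\section{Convergence to $\SLE_\kappa$}\label{sec:sle}

Fix $r_0>0$. For each $\delta$, start the exploration process from any reduced $r_0$-regular state. Let $P_k$ and $\psi_k$ be the polygon and the conformal map after $k$ steps. The \emph{explored set} is $E_k=\psi_0(P_0\setminus P_k)\subset\overline\HH$. We define $g_k$, $t_k$ and the driving function $W_k$ by
$$
\psi_k\circ\psi_0^{-1}=g_k-W_k,\qquad g_k(\zeta)=\zeta+\frac{2t_k}{\zeta}+O(\zeta^{-2}),
$$
so that $g_k$ maps $\HH\setminus E_k$ onto $\HH$. We write $(g^{\SLE}_t)$ for the Loewner chain driven by $\sqrt\kappa B$.

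\begin{thmA}
Let $T>0$. As $\delta\to0$, the sequence $t_k$ exceeds $T$ with probability tending to $1$, and its largest increment until then tends to $0$ in probability. Moreover, the exploration process can be coupled with $B$ so that the following quantities tend to $0$ in probability, uniformly over the $k$ with $t_k\leq T$:
\begin{enumerate}
\item[(i)] $|W_k-\sqrt\kappa B_{t_k}|$;
\item[(ii)] the supremum of $|g_k^{-1}-(g^{\SLE}_{t_k})^{-1}|$ on any compact subset of $\HH$;
\item[(iii)] if $\kappa\leq4$, the Hausdorff distance between $E_k\cup\{0\}$ and $\gamma([0,t_k])$.
\end{enumerate}
\end{thmA}

\begin{proof}
Consider first a step made from an $r$-regular state. Everything that it discards is cut off from $0$, together with the old window, by a connected set of diameter $O(\delta)$. By Lemma \ref{lem:small}, the image under $\psi_k$ of the discarded part and of the new marked vertex is within $o(1)$ of the origin. Hence $t_{k+1}-t_k$ and $W_{k+1}-W_k$ are $o(1)$. By the standard estimate for small hulls (\cite{Law}, Proposition 3.46),
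\begin{equation}\label{eq:loewner}
g_{k+1}(\zeta)-g_k(\zeta)=\frac{2(t_{k+1}-t_k)}{g_k(\zeta)-W_k}\,\big(1+o(1)\big)
\end{equation}
as long as $|g_k(\zeta)-W_k|$ is bounded below.

Fix a level $R$, and let $\sigma$ be the first time when $t_k$ or $|W_k|$ reaches $R$. By \eqref{eq:loewner}, as long as $t_k$ and $|W_k|$ stay below $R+2$, the explored set and the image under $\psi_0$ of the marked vertex stay in a disc of radius $C(R)$. We can thus choose $r$, depending on $R$ and $r_0$, so that all the corresponding states are $r$-regular. In particular, the process cannot stop earlier, and the stopping times of Lemma \ref{lem:lsw} are finite.

Let $k\leq\sigma$ and $m$ be as in that lemma, and write $\Delta t=t_m-t_k$, $\Delta W=W_m-W_k$ and $\zeta_i=\psi_k(z_i)$. For $\delta$ small depending on $\eps$, \eqref{eq:loewner} gives
$$
\psi_m(z_i)=\zeta_i-\Delta W+\frac{2\Delta t}{\zeta_i}+O(\eps^3).
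$$
By \eqref{eq:der} and Taylor's formula,
$$
\frac{\Phi(\psi_m(z_i))-\Phi(\zeta_i)}{C_\kappa}=-\zeta_i^{-4/\kappa}\Delta W-\frac2\kappa\,\zeta_i^{-4/\kappa-1}\big((\Delta W)^2-\kappa\Delta t\big)+O(\eps^3).
$$
By Proposition \ref{prop:mart} and optional stopping, $\EE[u_m(z_i)\mid\F_k]=u_k(z_i)$. Proposition \ref{prop:obs} then shows that the conditional expectation of the left-hand side does not depend on $i$, up to $o(1)$. Thus, for some $\F_k$-measurable $X$ and for $i=1,2,3$,
$$
X+\zeta_i^{-4/\kappa}\,\EE[\Delta W\mid\F_k]+\frac2\kappa\,\zeta_i^{-4/\kappa-1}\,\EE[(\Delta W)^2-\kappa\Delta t\mid\F_k]=O(\eps^3).
$$
By Rolle's theorem, a non-zero combination of $1$, $\zeta^{-4/\kappa}$ and $\zeta^{-4/\kappa-1}$ has at most two positive zeros. The matrix of this system is therefore invertible, and its inverse is bounded by compactness. This proves \eqref{eq:key}.

By Lemma \ref{lem:lsw}, the driving function is close to $\sqrt\kappa B$ until time $\sigma$. When $R$ is large, $\sqrt\kappa|B|$ is unlikely to reach $R-1$ before time $T$, so that $t_\sigma>T$ with high probability. Letting $R\to\infty$ gives the first assertion and (i).

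Equation \eqref{eq:loewner} is a consistent discretization of Loewner's equation, whose solutions depend continuously on the driving function as long as they stay away from it. Applying this to the backward flow gives (ii).

Finally, let $\kappa\leq4$ and $t\leq T$. On a compact subset of $\overline\HH\setminus\gamma([0,t])$, the SLE flow stays away from the driving function until time $t$. The discrete flow then does too, so this compact set is eventually disjoint from $E_k$ when $t_k\to t$. As the sets $E_k$ are bounded, all their limit points lie in $\gamma([0,t])$. Conversely, by (ii) and the Carath\'eodory kernel theorem, each point of $\gamma((0,t])$ is a limit of points of $E_k$. Uniformity in $t$ follows from the monotonicity of the explored sets and the continuity of $\gamma$. This proves (iii).
\end{proof}

\end{document}
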